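\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}_f}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bi-Lipschitz charts on manifolds with almost maximal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a ball with almost nonnegative Bakry-\'Emery Ricci curvature
and almost Euclidean volume contains a ball of definite size which is
$(1+\epsilon)$-bi-Lipschitz to a Euclidean domain. As a consequence, a
non-collapsed Ricci limit space is locally bi-Lipschitz to a smooth Riemannian
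manifold outside a closed set of codimension at least 2. This settles the
bi-Lipschitz problem left open by the work of Cheeger and Colding.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In [CC], Cheeger and Colding proved that a non-collapsed limit of manifolds
with Ricci curvature bounded below is locally bi-H\"older to a smooth
Riemannian manifold outside a closed set of codimension at least 2. Whether
bi-H\"older can be improved to bi-Lipschitz is Open Problem 2.2 in Naber's
list [N]. The answer is yes for surfaces [BL], under a lower sectional
curvature bound [BGP], and under a lower injectivity radius bound ([AC]; see
[HZ] for synthetic Ricci bounds). In general, the strongest result we know is
the canonical Reifenberg theorem of Cheeger, Jiang and Naber [CJN] (see
[HHWZ, Theorem 2.10] for a recent formulation): harmonic charts are Lipschitz
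and have H\"older inverses. Harmonic charts cannot do better, since they
degenerate at cone points [DN]. The charts obtained from the Ricci flow in
dimension 3 are also bi-H\"older [ST]. Colding and Naber [CN] embedded uniform
Reifenberg limit spaces into a Hilbert space by bi-Lipschitz maps, but this
gives no charts.

Our approach has a parallel in the work of Wang and Zhu [WZ2] on weak almost
K\"ahler-Ricci solitons, which builds on [TW]. They smooth the metric by a
flow, modify the flow by a vector field, and bound the change of distances by
the part of the Ricci tensor which the vector field fails to cancel. In their
setting the vector field is given and this part tends to zero. We have
no soliton at hand, so the vector field has to be constructed.
In place of the Ricci flow we smooth by averaging the metric in harmonic
coordinates. From one scale to the next, the averaged metric changes by an
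amount controlled by a nonnegative tensor $\tQ$, an average of Ricci curvature
and Hessian terms. At a cone point the sum of $\tQ$ over all scales diverges.

Two further ingredients are needed. The first is a cone-splitting estimate
(Section 2): in the direction joining any two points, $\tQ$ is bounded by the
failure of the space to be conical at these points, and this failure is
summable over scales. It is a version of the sharp cone-splitting theorem of
[CJN] for a prescribed direction in one fixed chart, and it rests on Colding's
monotonicity formula [C3]. The second is the choice of the vector field
(Section 3). On each ball we stretch the chart about the most conical point, at
a rate proportional to $\tQ$ and to the distortion accumulated so far. The
distortion then obeys a maximum principle. Superposed stretchings were used for
conformally flat metrics by Bonk, Heinonen and Saksman [BHS].

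Write $\Ric_f=\Ric+\nabla^2f$, and let $\omega_n$ be the volume of the unit
ball of $\R^n$. Our main result is the following. Its principal case is $f=0$.

\begin{theo}\label{main}
For $n\ge3$ and $\epsilon>0$ there are $\delta,r_*>0$ with the following
property. Let $(M^n,g)$ be complete, $p\in M$, $f\in C^\infty(M)$, and
\[
\Ric_f\ge-\delta g,\qquad|\nabla f|\le\delta,\qquad
\vol(B_1(p))\ge(1-\delta)\omega_n .
\]
Then there is a map $\Phi:B_{r_*}(p)\to\R^n$ such that, for all $x,y$,
\[
(1+\epsilon)^{-1}d(x,y)\le|\Phi(x)-\Phi(y)|\le(1+\epsilon)\,d(x,y).
\]
\end{theo}

\begin{theo}\label{limit}
Let $(X,d)$ be a pointed Gromov-Hausdorff limit of complete manifolds
$(M_i^n,g_i,p_i)$, $n\ge3$, with $\Ric_{f_i}\ge-(n-1)g_i$, $|\nabla f_i|\le A$
and $\vol(B_1(p_i))\ge v>0$. For every $\epsilon>0$ there are an open set
$U$ containing the regular set of $X$, a smooth structure on $U$, and a smooth
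Riemannian metric $\hat g$, such that the identity $(U,d)\to(U,\hat g)$ is
locally $(1+\epsilon)$-bi-Lipschitz. In particular
$\dim_{\mathcal H}(X\setminus U)\le n-2$.
\end{theo}

\begin{theo}\label{stable}
Let $N^n$ be a closed Riemannian manifold, $n\ge3$, and let $\epsilon>0$. Every
closed $M^n$ with $\Ric\ge-(n-1)$ which is sufficiently Gromov-Hausdorff close
to $N$ is $(1+\epsilon)$-bi-Lipschitz homeomorphic to $N$. In particular, if
$\Ric\ge n-1$ and $\vol(M)\ge\vol(S^n)-\delta(n,\epsilon)$, then $M$ is
$(1+\epsilon)$-bi-Lipschitz to the round sphere.
\end{theo}

Section 1 introduces the smoothing, and Section 2 proves the cone-splitting
estimate. In Section 3 we modify the smoothing and estimate its distortion. The
three theorems are proved in Section 4.

\section{A smoothing of the metric in harmonic coordinates}

In Sections 1--3, $(M,g,f)$ is as in Theorem \ref{main}. We rescale so that the
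volume condition holds for $B_{1000}(p)$, and we assume $f(p)=0$. Integrals are
taken against $dm=e^{-f}d\vol$. The corresponding divergence and Laplacian are
$\dv$ and $\Delta_f$, and harmonic means $\Delta_f$-harmonic. Constants $C,c>0$
depend only on $n$ and on their subscripts. We use the following known facts.

\smallskip
(F1) For $x\in B_{100}(p)$ and $r\le100$, the ball $B_r(x)$ is
$\Psi r$-Gromov-Hausdorff close to a Euclidean ball and has measure
$(1\pm\Psi)\omega_nr^n$, where $\Psi\to0$ as $\delta\to0$. There is a harmonic
map $b:B_{50}(p)\to V=\R^n$ with
$\fint_{B_{50}(p)}|\ip{\nabla b^\alpha}{\nabla b^\beta}-\delta^{\alpha\beta}|\le\Psi$.
See [C1], [CC] for $f=0$, and [WW], [WZ1] in general.

(F2) Since $\Ric_f-df\otimes df\ge-2\delta g$, the Poincar\'e and mean value
inequalities and the Cheng-Yau gradient estimate hold [S], [L]. There are
cut-off functions, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with
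$|\nabla\phi|^2+|\Delta_f\phi|\le Cr^{-2}$ [MN]. Let $\Gamma$ be the Dirichlet
Green function of a smooth domain between $B_{50}(p)$ and $B_{60}(p)$,
normalized by $-c_n\Delta_f\Gamma(x,\cdot)=\delta_x$ with
$c_n^{-1}=n(n-2)\omega_n$. On $B_{20}(p)\times B_{20}(p)$,
\begin{equation}\label{green}
C^{-1}d^{2-n}\le\Gamma\le Cd^{2-n},\qquad|\nabla\Gamma|\le Cd^{1-n}.
\end{equation}

(F3) A \emph{blow-up sequence} is a sequence of such manifolds with
$\delta\to0$, with base points $x\in B_{10}(p)$, rescaled by radii $r\to0$. By
(F1) it converges to $\R^n$ in the measured sense. Functions bounded in
$W^{1,2}_{loc}$ subconverge strongly in $L^2_{loc}$ and weakly in
$W^{1,2}_{loc}$. Locally bounded harmonic functions subconverge locally
uniformly and strongly in $W^{1,2}_{loc}$ [GMS], [AH]. We omit the index of the
sequence and pass to subsequences freely.

\smallskip
Put $\Ric^+=\Ric_f+\delta g\ge0$ and
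\[
\cE(u,v)=\ip{\nabla^2u}{\nabla^2v}+\Ric^+(\nabla u,\nabla v).
\]
For any symmetric bilinear form $B$ we write $B(u)=B(u,u)$. Integrating the
Bochner formula gives, for $r\le1$,
\begin{equation}\label{cacc}
\int_{B_r}\big(\cE(v)+r^{-2}|\nabla v|^2\big)\le
C\int_{B_{4r}}\big((\Delta_fv)^2+r^{-4}v^2\big).
\end{equation}
Points have zero capacity, so this also holds if $v$ is Lipschitz and smooth
outside a finite set.

For $\ell\in V^*$ let $u_\ell=\ell\circ b$. The inverse metric in the chart $b$
is $\cG(\ell,\ell')=\ip{\nabla u_\ell}{\nabla u_{\ell'}}$, and it satisfies
\begin{equation}\label{boch}
\tfrac12\Delta_f\cG(\ell,\ell')=\cE(u_\ell,u_{\ell'})-\delta\,\cG(\ell,\ell').
\end{equation}
Its smoothing at scale $r$ is $G(x,r)=\fint_{B_r(x)}\cG$. The first lemma is
the transformation theorem of [CJN]. We repeat the argument because of the
weight.

\begin{lem}\label{transf}
Given $\eta>0$, if $\delta$ is small, then for $x\in B_{10}(p)$ and $r\le10$
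the form $G(x,r)$ is positive definite and
\begin{equation}\label{tr}
\fint_{B_r(x)}|\cG-G(x,r)|_{G(x,r)}\le\eta .
\end{equation}
Along a blow-up sequence, $r^{-1}G(x,r)^{-1/2}(b-b(x))$ subconverges to a
linear isometry.
\end{lem}

\begin{proof}
We may take $\eta$ small. If \eqref{tr} holds at $r$, then $G(x,r')$ is within
a factor $1\pm C\eta$ of $G(x,r)$ for $r/4\le r'\le r$. Suppose that \eqref{tr}
fails along a sequence with $\delta\to0$, and let $r$ be the largest radius at
which equality holds. By (F1), $r\to0$. After rescaling, the normalized maps
have mean square gradient at most $CR^{C\eta}$ on $B_R$ for $R\ge1$. They
converge to a harmonic map of subquadratic growth, which is linear. By strong
convergence the left side of \eqref{tr} tends to $0$, a contradiction. The
same limit argument proves the last assertion.
\end{proof}

Let $r_k=4^{-k}$ and $A_k(x)=B_{r_k}(x)\setminus B_{r_{k+1}}(x)$. For
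$x\in B_2(p)$ and $k\ge0$, define forms on $V^*$ by $G_k(x)=G(x,r_k)$ and
\[
Q_k(x)(\ell,\ell')=r_k^2\fint_{B_{r_k}(x)}\cE(u_\ell,u_{\ell'}),\qquad
\tQ_k(x)=2^{-k}I+\sum_{j=0}^k2^{j-k}Q_j(x).
\]
Here $I$ is the standard inner product. Assume $\delta\le\eta$. Lemma
\ref{transf}, the gradient estimate, and \eqref{boch} tested with a cut-off
function give
\begin{equation}\label{G}
|G_{k+1}-G_k|_{G_k}\le C\eta,\qquad\cG\le CG_k(x)\text{ on }B_{r_k}(x),\qquad
Q_k\le C\eta\,G_k.
\end{equation}
From this and the definition of $\tQ$, for $d(x,y)\le Lr_k$,
\begin{equation}\label{Q}
\tQ_k\le2\tQ_{k+1},\qquad\tQ_k(y)\le C_L\tQ_k(x),\qquad
\tQ_k\le C(\eta+2^{-k/2})G_k .
\end{equation}

\begin{lem}\label{osc}
For $L\ge1$ and $k$ large depending on $L$,
\[
\fint_{B_{Lr_k}(x)}|\cG(\ell,\ell')-G_k(x)(\ell,\ell')|\le
C_L\,\tQ_k(x)(\ell)^{1/2}\,\tQ_k(x)(\ell')^{1/2}.
\]
\end{lem}

\begin{proof}
By the first inequality in \eqref{Q} it suffices to treat $L=1$, $k\ge1$. Write
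$F=\cG(\ell,\ell')$ as
\[
F=F_0-c_n\int_{B_1(x)}\Gamma(\cdot,y)\Delta_fF(y)\,dm(y).
\]
Then $F_0$ is harmonic on $B_1(x)$ with $L^1$ norm at most $C|\ell||\ell'|$. So
its oscillation on $B_{r_k}(x)$ is at most $Cr_k|\ell||\ell'|$. If
$y\in B_{r_{k-1}}(x)$, the mean of $\Gamma(\cdot,y)$ on $B_{r_k}(x)$ is at most
$Cr_k^{2-n}$. If $y\in A_j(x)$ with $j\le k-2$, its oscillation there is at
most $Cr_kr_j^{1-n}$. By \eqref{boch}, the mean oscillation of $F$ is therefore
at most
\[
C\sum_{j\le k}4^{j-k}Q_j(\ell)^{1/2}Q_j(\ell')^{1/2}+C4^{-k}|\ell||\ell'|.
\]
Now apply the Cauchy-Schwarz inequality.
\end{proof}

\section{A cone-splitting estimate for the Ricci curvature}

Fix a pole $x\in B_2(p)$ and write $\Gamma=\Gamma(x,\cdot)$. Set
\[
\rho=\Gamma^{\frac1{2-n}},\quad h=\tfrac12\rho^2,\quad a=|\nabla\rho|^2,\quad
S=\nabla^2h-ag,\quad\cE_x=|S|^2+\Ric^+(\nabla h,\nabla h).
\]
By \eqref{green}, on $B_{20}(p)$ the function $\rho$ is comparable to
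$d(x,\cdot)$ and $a\le C$. Outside this ball $\rho\ge c$, by the maximum
principle. Away from $x$, direct computation gives
\begin{equation}\label{ids}
\begin{gathered}
\Delta_fh=na,\qquad\mathrm{tr}\,S=\ip{\nabla f}{\nabla h},\qquad
S(\nabla\rho)=\tfrac12\rho\nabla a,\\
\dv S=(n-1)\nabla a+\Ric_f(\nabla h)+a\nabla f .
\end{gathered}
\end{equation}
The Bochner formula for $|\nabla h|^2=2ha$ gives the weighted form of Colding's
identity [C3],
\begin{equation}\label{c3}
\Delta_f(a\Gamma)=2\rho^{-n}\big(|S|^2+\Ric_f(\nabla h,\nabla h)
+2a\,\mathrm{tr}\,S\big)=2\rho^{-n}\cE_x+O(\rho^{1-n}).
\end{equation}
If $u$ is harmonic and $\phi$ is a bounded function of $\rho$ supported in
$\{\rho<c\}$, then Green's formula on the sublevel sets of $\rho$ gives
\begin{equation}\label{mv}
\int(u-u(x))\,\phi(\rho)\,a=0,\qquad\int\phi(\rho)\ip{\nabla h}{\nabla u}=0 .
\end{equation}

Along a blow-up sequence, the rescaled $\Gamma$ converges to a harmonic
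function on $\R^n\setminus\{0\}$ comparable to $|y|^{2-n}$. It has the same flux
as $|y|^{2-n}$, so the two are equal. Hence
\begin{equation}\label{aone}
\rho\to|y|\text{ locally uniformly},\qquad a\to1\text{ in }L^1_{loc}.
\end{equation}
We measure the failure of the space to be conical at $x$ by
\[
e_j(x)=r_j^{-n}\int_{A_j(x)}\cE_x,\qquad
E_k(x)=2^{-k/2}+\sum_{j\ge0}2^{-|k-j|/2}e_j(x).
\]
Note that $E_j\le2^{|k-j|/2}E_k$.

\begin{lem}\label{excess}
(a) The sum $\sum_{k\ge k_0}E_k(x)$ tends to $0$, uniformly in $x$, as
$\delta\to0$ and $k_0\to\infty$.

(b) There are numbers $a_k(x)$, $|a_k(x)|\le C$, such that for $L\ge1$ and
$Lr_k\le1/4$,
\[
\fint_{B_{Lr_k}(x)}\big(\cE_x+|a-a_k(x)|+|a-a_k(x)|^2\big)\le C_LE_k(x).
\]
\end{lem}

\begin{proof}
In \eqref{c3} we may replace $a\Gamma$ by $(a-1)\Gamma$. Test with a cut-off
function supported in $B_{2r_j}\setminus B_s$ and equal to $1$ on
$B_{r_j}\setminus B_{2s}$. This gives
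\[
\sum_{i\ge j}e_i\le C\fint_{B_{2r_j}(x)}|a-1|
+C\liminf_{s\to0}\fint_{B_{2s}(x)}|a-1|+Cr_j .
\]
The right side is bounded. By \eqref{aone} it is small when $\delta$ is small
and $j$ is large. This implies (a).

Let $\mu=c_n\Delta_f(a\Gamma)\,dm$ on $B_1(x)\setminus\{x\}$, so that
$|\mu|(A_j)\le C(e_j+r_j)$. The function
$a\Gamma+\int\Gamma(\cdot,y)\,d\mu(y)$ is harmonic on the punctured ball, and
its mean modulus on $A_j$ is at most $Cr_j^{2-n}$. So it equals
$c_0\Gamma+F_0$, with $F_0$ harmonic on $B_1(x)$ and $|c_0|+|F_0|\le C$ on
$B_{1/2}(x)$. Thus
\[
a(z)=c_0+\frac{F_0(z)}{\Gamma(z,x)}
-\int\frac{\Gamma(z,y)}{\Gamma(z,x)}\,d\mu(y).
\]
Let $z\in A_k$, $k\ge1$, and $y\in A_j$. By \eqref{green}, the ratio in the
integral is $1+O(4^{k-j})$ if $j\ge k+2$, and is $O(4^{j-k})$ if $j\le k-2$. For
$|j-k|\le1$ its mean in $z$ is bounded. With $a_k=c_0-\mu(B_{r_k}(x))$ we get
\[
\fint_{A_k}|a-a_k|\le C\sum_j4^{-|k-j|}(e_j+r_j)\le CE_k .
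\]
Also $|a_j-a_k|\le C2^{|k-j|/2}E_k$. Summing over annuli proves (b), since $a$
is bounded.
\end{proof}

In the blow-up arguments below we rescale by $r_k$, and we change $b$ by an
affine map so that $b(x)=0$, $G_k(x)=I$, and $b$ converges to the identity of
$\R^n$. The symbols $O$ and $o$ refer to each fixed ball $B_R(x)$, with
constants depending on $R$. The next lemma says that at an almost conical point
the energy of a coordinate function does not drop from one scale to the next.

\begin{lem}\label{homog}
Consider a blow-up sequence at scales $r_k$, with covectors $\ell$ and numbers
$\tau>0$ such that $G_k(x)(\ell)$ and $\tau$ are bounded and
\[
E_k(x)=o(\tau^2),\qquad Q_{k-m}(x)(\ell)\le2^m\tau^2\quad(0\le m\le k).
\]
In the rescaled picture let $u=u_\ell$, $X=\nabla h/a_k(x)$ and
$U=\ip X{\nabla u}$. Then

(a) $U-u=o(\tau)$ in $L^2$;

(b) $Q_{k+1}(x)(\ell)\ge Q_k(x)(\ell)-o(\tau^2)$.
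\end{lem}

\begin{proof}
Write $E=E_k(x)$ and $\bar a=a_k(x)$. By \eqref{aone} and Lemma \ref{excess},
$\bar a\to1$. The functions $u$, $|\nabla u|$ and $|X|$ are $O(1)$. After
rescaling, $|\nabla f|$ and $|\Ric^+-\Ric_f|$ are at most $CE$. Since
$\int\cE(u)=O(\tau^2)$ and $\int\cE_x=O(E)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{mixed}
|\ip S{\nabla^2u}|+|\Ric_f(\nabla h,\nabla u)|+|\nabla f|+|a-\bar a|
=o(\tau^2)\quad\text{in }L^1.
\end{equation}

(a) We have
\begin{equation}\label{gradU}
\nabla(U-u)=\nabla^2u(X)+\bar a^{-1}\big(S+(a-\bar a)g\big)(\nabla u).
\end{equation}
Hence $\fint_{B_R}|\nabla(U-u)|^2\le CR^{1/2}\tau^2+o(\tau^2)$ for $R\ge1$, with
$C$ independent of $R$. By \eqref{mv}, $\int\phi(\rho)(U-u)=O(E)$ for each
compactly supported $\phi$. So $(U-u)/\tau$ is bounded in $W^{1,2}_{loc}$, and
its limit $v$ has zero mean on the spheres about $0$. The Bochner formula gives
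\begin{align*}
\bar a\,\Delta_f(U-u)={}&2\ip S{\nabla^2u}+2\Ric_f(\nabla h,\nabla u)\\
&+2a\ip{\nabla f}{\nabla u}+n\,\dv\big((a-\bar a)\nabla u\big).
\end{align*}
By \eqref{mixed}, $v$ is harmonic. Its gradient grows sublinearly, so $v$ is
linear.

Let $\beta$ be a component of $b$, and let $\chi\in C_c^\infty([0,\infty))$ be
nonincreasing, nonzero, and constant near $0$. Since
$\dv\nabla^2u=\Ric_f(\nabla u)$,
\[
\int\chi'(h)\nabla^2u(\nabla h,\nabla\beta)
=-\int\chi(h)\big(\ip{\nabla^2u}{\nabla^2\beta}
+\Ric_f(\nabla u,\nabla\beta)\big)=o(\tau).
\]
Here we used $\int\cE(\beta)\to0$, which follows from \eqref{G}. By
\eqref{gradU}, in the limit $\int\chi'(|y|^2/2)\,\partial_\beta v=0$. Thus
$\nabla v=0$, and so $v=0$.

(b) For a function $F$, define a distribution $[F]$ in the variable
$s=\log\rho\in\R$ by $[F](\phi)=\int F\phi(\log\rho)\rho^{-n}$. Put
$\mathcal D=\partial_s+n-2$. Since $\dv(\rho^{-n}\nabla h)=0$, integration by
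parts gives
\begin{equation}\label{rules}
[\ip{\nabla h}{\nabla F}]=[aF]',\qquad
[\rho^2\dv Y]=\mathcal D[\ip Y{\nabla h}].
\end{equation}
Write $\equiv$ for equality up to $o(\tau^2)$ on each fixed test function. By
\eqref{mixed}, $[aF]\equiv\bar a[F]$ whenever $F=O(1)$.

We claim that $[S(\nabla u,\nabla u)]\equiv0$. For
$\psi\in C_c^\infty(0,\infty)$, pair $\dv S$ with $\psi(\rho)u\nabla u$ and use
\eqref{ids}:
\begin{align*}
\int\psi S(\nabla u,\nabla u)=&-\int\psi u\big(\ip S{\nabla^2u}
+\Ric_f(\nabla h,\nabla u)+a\ip{\nabla f}{\nabla u}\big)\\
&-\int\big(\tfrac12\rho\psi'+(n-1)\psi\big)u\,\ip{\nabla(a-\bar a)}{\nabla u}.
\end{align*}
The first integral is $o(\tau^2)$ by \eqref{mixed}. So is the second, after one
more integration by parts. This proves the claim.

Let $N=[uU]$ and $W=[\rho^2|\nabla u|^2]$. Taking $F=u^2$ and $Y=u\nabla u$ in
\eqref{rules}, we get
\[
[u^2]'\equiv2N,\qquad W=\bar a\,\mathcal DN .
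\]
Next take $Y=U\nabla u-\frac12|\nabla u|^2X$. Then
\[
\bar a\,\dv Y=S(\nabla u,\nabla u)+(1-\tfrac n2)a|\nabla u|^2,\qquad
\ip Y{\nabla h}=\bar aU^2-\frac a{2\bar a}\rho^2|\nabla u|^2 .
\]
By the claim, $W'\equiv2\bar a\,\mathcal D[U^2]$. By (a),
$[U^2]\equiv2N-[u^2]$. Therefore
\[
W''\equiv2\bar a\,\mathcal D(2N'-2N)=4W'-4W.
\]
Since $W=e^{2s}[|\nabla u|^2]$, this means $[|\nabla u|^2]''\equiv0$. Now
\eqref{boch} and \eqref{rules} give
\[
2[\rho^2\cE(u)]'\equiv\bar a\,\mathcal D[|\nabla u|^2]''\equiv0 .
\]
Let $\nu$ be a weak limit of $\tau^{-2}\cE(u)\,dm$. The last relation says that
$\nu(B_R)=\nu(\{0\})+c_1R^{n-2}$ for some $c_1\ge0$. So spheres about $0$ are
$\nu$-null and $4^{n-2}\nu(B_{1/4})\ge\nu(B_1)$. This is (b).
\end{proof}

\begin{lem}\label{doubling}
If $\delta\le\delta(n)$, then $\tQ_k(x)\le C\big(Q_k(x)+E_k(x)G_k(x)\big)$ for
all $k$.
\end{lem}

\begin{proof}
Fix $\ell$ and omit it from the notation. There is $c>0$ such that, for small
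$\delta$,
\begin{equation}\label{impl}
Q_{j-m}\le2^mQ_j\ \ (0\le m\le j)\ \text{ and }\ E_jG_j\le cQ_j
\quad\Longrightarrow\quad Q_{j+1}>\tfrac23Q_j .
\end{equation}
Otherwise, take counterexamples with $c,\delta\to0$ and $G_j=1$. Then
$2^{-j/2}\le E_j\to0$, so they form a blow-up sequence. This contradicts Lemma
\ref{homog}(b) with $\tau^2=Q_j$.

Choose $j\le k$ to maximize $m_j=(2/3)^{k-j}Q_j$. By the definition of $\tQ$
and \eqref{G}, $\tQ_k\le4m_j+CE_kG_k$. If $j=k$ we are done. If $j<k$, then
$Q_{j-m}\le(3/2)^mQ_j$ and $Q_{j+1}\le\frac23Q_j$. By \eqref{impl} and
\eqref{G},
\[
cQ_j\le E_jG_j\le(3/2)^{k-j}E_kG_k .
\]
Hence $m_j\le CE_kG_k$.
\end{proof}

\begin{prop}\label{split}
Let $L\ge1$ and $\delta\le\delta(n,L)$. Let $x,x'\in B_2(p)$ with
$d(x,x')\le Lr_k$, and let $\ell=r_k^{-1}G_k(x)^{-1}(b(x')-b(x))$. Then
\[
\tQ_k(x)(\ell)\le C_L\big(E_k(x)+E_k(x')\big).
\]
\end{prop}

\begin{proof}
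Otherwise there is a sequence with $\delta\to0$ along which
$E=E_k(x)+E_k(x')=o(\tau^2)$, where $\tau^2=\tQ_k(x)(\ell)$. Since $\tau$ is
bounded, $k\to\infty$, and Lemma \ref{homog} applies. In the rescaled picture
put $\xi=b(x')$, so that $u=\xi\cdot b$. Let $H=h/a_k(x)$, and let $H'$ be the
corresponding function with pole $x'$. By Lemma \ref{excess}(b), both Hessians
equal $g+O(\sqrt E)$ in $L^2$, and $w=H-H'$ satisfies
\begin{equation}\label{w}
\int\big(\cE(w)+(\Delta_fw)^2\big)=O(E)=o(\tau^2).
\end{equation}
We compare $w$ with $u$. Set
\[
H_t=H-tu+\tfrac12t^2|\xi|^2\quad(0\le t\le1),\qquad v=H'-H_1-c_0,
\]
where the constant $c_0$ makes $\int_{B_1}v=0$. By \eqref{aone}, $H_t$ converges
locally uniformly to $\frac12|y-t\xi|^2$, while $c_0\to0$ and $v\to0$ locally
uniformly. Note that $u-w-v$ is constant.

\emph{Step 1.} Fix a nonincreasing, nonzero $\psi\in C^\infty(\R)$ which is
constant on $(-\infty,1]$ and vanishes on $[2,\infty)$. The integrals below are
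taken over a fixed large ball, in which the integrands are compactly supported.
We claim that
\begin{equation}\label{center}
\int(b-\xi)\big(\psi(H_1+v)-\psi(H_1)\big)=O(\tau).
\end{equation}
Since $H_1+v=H'-c_0$, formula \eqref{mv} at $x'$ and Lemma \ref{excess}(b) give
$\int(b-\xi)\psi(H_1+v)=O(E)$. In the same way,
$F(t)=\int(b-t\xi)\psi(H_t)$ satisfies $F(0)=O(E)$. As $u$ is harmonic, we can
compute $F'(t)$ by applying $\partial_t+\nabla_{\nabla u}$ to the integrand. We
have
\begin{align*}
(\partial_t+\nabla_{\nabla u})(b-t\xi)&=\cG\xi-\xi,\\
(\partial_t+\nabla_{\nabla u})H_t&=U-u+t(|\xi|^2-|\nabla u|^2).
\end{align*}
Both are $O(\tau)$ in $L^1$, by Lemma \ref{osc} and Lemma \ref{homog}(a). So
$F(1)=O(\tau)$, and \eqref{center} follows.

\emph{Step 2.} Let $\omega=\tau+\|v\|_{L^2(B_1)}$. By \eqref{w},
$\Delta_fv=o(\tau)$ in $L^2$, and
\[
R^2\fint_{B_R}|\nabla^2v|^2\le CR^{1/2}\tau^2+o(\tau^2)\qquad(R\ge1).
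\]
Apply \eqref{cacc} on $B_{1/4}$, and then the Poincar\'e inequality to
$|\nabla v|$ on successively larger balls. This gives
$\fint_{B_R}|\nabla v|^2\le CR^{1/2}\omega^2+o(\tau^2)$. So $v/\omega$ converges
to a harmonic function of subquadratic growth with zero mean on $B_1$, that
is, to $\zeta\cdot y$ for some $\zeta\in\R^n$.

If $\tau=o(\omega)$, then $\zeta\ne0$. But dividing \eqref{center} by $\omega$
gives in the limit
\[
\int(y-\xi)(\zeta\cdot y)\,\psi'(|y-\xi|^2/2)\,dy=0,
\]
which forces $\zeta=0$. Hence $\omega=O(\tau)$.

\emph{Step 3.} The function $v_1=v-\omega\,\zeta\cdot b$ and its Laplacian are
now $o(\tau)$ in $L^2$. By \eqref{cacc}, $\int_{B_1}\cE(v_1)=o(\tau^2)$. By
\eqref{G}, $\int_{B_1}\cE(\omega\,\zeta\cdot b)=o(\tau^2)$. Together with
\eqref{w}, these give $Q_k(x)(\ell)=o(\tau^2)$. Lemma \ref{doubling} then yields
$\tau^2=o(\tau^2)$, a contradiction.
\end{proof}

\section{Estimate for the distortion}

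We now work with vectors $\xi\in V$. The smoothed metric is
$g_k(x)=G_k(x)^{-1}$, with norm $|\cdot|_{k,x}$. The dual norm is denoted in the
same way. Put
\begin{gather*}
q_k(x)(\xi,\zeta)=\tQ_k(x)\big(g_k(x)\xi,\,g_k(x)\zeta\big),\\
\|\xi\|_{k,x}=q_k(x)(\xi)^{1/2},\qquad\sigma_k(x)=E_k(x)^{1/2}.
\end{gather*}
Thus $\|\cdot\|_{k,x}$ measures curvature, and $|\cdot|_{k,x}$ measures length.

\begin{lem}\label{list}
For every small $\eta>0$, if $\delta$ is small and $k_0$ is large, the following
hold for $k\ge k_0$ and $x,y\in B_1(p)$ with $d(x,y)\le200r_k$.
\begin{enumerate}
\item[(P1)] $\big||b(x)-b(y)|_{k,x}-d(x,y)\big|\le\eta r_k$, and
$|b(x)-b(y)|_{k,x}\le Cd(x,y)$.
\item[(P2)] $\|\xi\|_{k,x}\le\eta|\xi|_{k,x}$.
\item[(P3)] $|(g_{k'}(y)-g_k(x))(\xi,\zeta)|\le C\|\xi\|_{k,x}\|\zeta\|_{k,x}$
for $k'=k,k+1$.
\item[(P4)] $\|\xi\|_{k,y}\le C\|\xi\|_{k,x}$,
$\|\xi\|_{k,x}\le\frac32\|\xi\|_{k+1,x}$, and
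$\sigma_k(x)\le\frac32\sigma_{k+1}(x)$.
\item[(P5)] $\|b(x)-b(y)\|_{k,x}\le Cr_k(\sigma_k(x)+\sigma_k(y))$.
\item[(P6)] $\sum_{k\ge k_0}\sigma_k(x)^2\le\eta^2$.
\end{enumerate}
The constants $C$ do not depend on $\eta$.
\end{lem}

\begin{proof}
(P1) and (P2) follow from Lemma \ref{transf}, \eqref{G} and \eqref{Q}. (P5) is
Proposition \ref{split}, and (P6) is Lemma \ref{excess}(a).

Choose a basis with $G_k(x)=I$, and write $G_{k'}(y)=I+B$. Lemma \ref{osc} gives
$|B(\xi,\zeta)|\le C\|\xi\|_{k,x}\|\zeta\|_{k,x}$. In particular
$|B\xi|\le C\eta\|\xi\|_{k,x}$. Now (P3) follows from
$(I+B)^{-1}-I=-B+B(I+B)^{-1}B$. It implies that the $\tQ_k(x)$-seminorms of
$g_{k'}(y)\xi$ and $g_k(x)\xi$ agree up to a factor $1+O(\eta^2)$. Hence (P4)
follows from \eqref{Q} and $E_k\le\sqrt2E_{k+1}$.
\end{proof}

Fix $\epsilon\in(0,\frac14)$. Let $\Lambda=C_0/\epsilon$, where $C_0=C_0(n)\ge1$
will be chosen in Proposition \ref{max}. Then take $\eta$ so small that
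$\Lambda\eta\le c(n)\epsilon$, and choose $\delta,k_0$ by Lemma \ref{list}. No
constant $C$ below depends on $\Lambda$ or $\eta$.

Let $\Omega_k=B_{r_{k_0}+100r_k}(p)$. We construct maps $\Phi_k$ into $\R^n$,
$k\ge k_0$, with $d\Phi_k=J_k\circ db$ and $J_k(x)\in\mathrm{Hom}(V,\R^n)$. The
\emph{distortion} of $\Phi_k$ is the $g_k$-self-adjoint endomorphism
\[
P_k=g_k^{-1}J_k^TJ_k-\mathrm{Id}.
\]
Let $|P_k|$ be the largest modulus of its eigenvalues. We start with
$\Phi_{k_0}=G_{k_0}(p)^{-1/2}b$. By (P2) and (P3), $|P_{k_0}|\le C\eta^2$ on
$\Omega_{k_0}$. Suppose inductively that
\begin{equation}\label{ind}
|P_j|\le\epsilon\quad\text{on }\Omega_j,\qquad k_0\le j\le k .
\end{equation}

Choose a maximal $r_k$-separated set $\{z_{k,i}\}$ in $\Omega_{k+1}$, and let
$B_{k,i}=\overline B_{10r_k}(z_{k,i})\subset\Omega_k$. The set
$I_k(x)=\{i:x\in B_{k,i}\}$ has at most $C$ elements. Fix a smooth
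$\psi:\R\to[0,1]$ with $\psi=1$ on $(-\infty,2]$ and $\psi=0$ on $[3,\infty)$.
Fix also a smooth $\Theta\ge\frac12$ with $\Theta(t)=t$ for $t\ge1$. Set
\[
\psi_i=\psi\big(|b-b(z_{k,i})|_{k,z_{k,i}}/r_k\big)\ \text{ on }
B_{20r_k}(z_{k,i}),\qquad\phi_{k,i}=\psi_i\big/\Theta\big(\textstyle\sum_m\psi_m\big).
\]
By (P1), $\psi_i$ vanishes outside $B_{4r_k}(z_{k,i})$, and we extend it by
zero. Also $\sum_i\phi_{k,i}=1$ on $\Omega_{k+1}$. On a ball
$\overline B_{5r_k}(x)$ only the indices in $I_k(x)$ contribute. There the
formula writes $\phi_{k,i}$ as a smooth function of $b$, whose $m$-th derivative
has $g_k(x)$-norm at most $Cr_k^{-m}$ for $m\le2$. We denote its first
derivative by $D\phi_{k,i}\in V^*$.

In each $B_{k,i}$ choose an almost most conical point $x_{k,i}$, meaning that
$\sigma_k(x_{k,i})\le2\inf_{B_{k,i}}\sigma_k$. Put $c_{k,i}=b(x_{k,i})$. Define
$T_{k,i}:\R^n\to V$ and $L_{k,i}:V\to\R^n$ by
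\begin{equation}\label{L}
T_{k,i}=\big(g_k^{-1}J_k^T-J_k^{-1}\big)(x_{k,i}),\qquad
\ip w{L_{k,i}\zeta}=-\Lambda\,q_k(x_{k,i})(T_{k,i}w,\zeta).
\end{equation}
Observe that $T_{k,i}=(P_kJ_k^{-1})(x_{k,i})$. The next map is
\begin{equation}\label{step}
\Phi_{k+1}=\Phi_k+\sum_i\phi_{k,i}\,L_{k,i}(b-c_{k,i}).
\end{equation}
This is one step of the vector field by which we modify the smoothing. We have
$J_{k+1}=J_k+D_k$, where
\begin{equation}\label{D}
D_k=\sum_i\Big(\phi_{k,i}L_{k,i}+L_{k,i}(b-c_{k,i})\otimes D\phi_{k,i}\Big).
\end{equation}

Fix $x\in\Omega_{k+1}$, and drop $x$ from the norms and from $\sigma_j$. By (P2)
and (P3), the norms $|\cdot|_j$ and $|\cdot|_l$ agree up to a factor
$1.01^{|j-l|}$. For $j\le k$ and $i\in I_j(x)$, the hypothesis \eqref{ind} and
(P2), (P4), (P5) give
\begin{equation}\label{Lb}
\begin{gathered}
|L_{j,i}\zeta|\le C\Lambda\eta\|\zeta\|_j,\qquad
|L_{j,i}^Tw|_j\le C\Lambda\eta\|T_{j,i}w\|_j,\\
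\|b(x)-c_{j,i}\|_j\le Cr_j\sigma_j .
\end{gathered}
\end{equation}
The last inequality uses the choice of $x_{j,i}$. In particular $D_k(x)$ has
operator norm at most $C\Lambda\eta^2$, and so $|P_{k+1}(x)|\le\frac12$.

Let $\xi$ be a $g_{k+1}(x)$-unit eigenvector of $P_{k+1}(x)$ with eigenvalue
$\lambda$, and put
\[
w=J_{k+1}(x)\xi,\qquad s=\|\xi\|_k,\qquad\sigma=\sigma_k,\qquad t=s+\sigma .
\]
Then $J_{k+1}(x)^Tw=(1+\lambda)g_{k+1}(x)\xi$. If the map $T_{k,i}$ were formed
at the point $x$ and level $k+1$, it would send $w$ to $\lambda\xi$. The next
lemma shows that the error is controlled by $t$ alone. This matters because
$t$ can be much smaller than the size of $q_k$.

\begin{lem}\label{freeze}
For $i\in I_k(x)$ we have $|T_{k,i}w-\lambda\xi|_k\le C\Lambda\eta\,t$.
\end{lem}

\begin{proof}
Define
\[
Z=\max_{k_0\le j\le k}\ \max_{i\in I_j(x)}2^{j-k}|T_{j,i}w-\lambda\xi|_j,\qquad
K=\Lambda\eta(t+\eta Z).
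\]
By (P4), $\|\xi\|_l+\sigma_l\le(3/2)^{k-l}t$ for $l\le k$. So for $m\in I_l(x)$,
\eqref{Lb} and (P2) give
\begin{equation}\label{three}
\begin{gathered}
|L_{l,m}\xi|+r_l^{-1}|L_{l,m}(b(x)-c_{l,m})|\le C\Lambda\eta\,(3/2)^{k-l}t,\\
|L_{l,m}^Tw|_l\le CK2^{k-l}.
\end{gathered}
\end{equation}
For $B\in\mathrm{Hom}(V,\R^n)$ let $N_l(B)=|B\xi|+|B^Tw|_l$. Since
$|\xi|_l\le C\cdot1.01^{k-l}$ and $|w|\le2$, \eqref{D} and \eqref{three} give
\begin{equation}\label{N1}
N_l(D_l(x))\le CK2^{k-l}.
\end{equation}

Now fix $j\le k$ and $i\in I_j(x)$, and let $y=x_{j,i}$. For $l<j$ we have
$d(x,y)\le20r_j\le5r_l$. Hence $D_l(y)-D_l(x)$ is the sum over $m\in I_l(x)$ of
\begin{align*}
&\big(\phi_{l,m}(y)-\phi_{l,m}(x)\big)L_{l,m}
+L_{l,m}(b(x)-c_{l,m})\otimes\big(D\phi_{l,m}(y)-D\phi_{l,m}(x)\big)\\
&\qquad+L_{l,m}(b(y)-b(x))\otimes D\phi_{l,m}(y).
\end{align*}
By (P1),
\[
|\phi_{l,m}(y)-\phi_{l,m}(x)|+r_l|D\phi_{l,m}(y)-D\phi_{l,m}(x)|_l\le C4^{l-j}.
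\]
By (P4) and \eqref{Lb},
\[
r_l^{-1}\|b(y)-b(x)\|_l\le C(3/2)^{j-l}4^{l-j}\sigma_j
\le C(3/2)^{k-l}4^{l-j}\sigma .
\]
Together with \eqref{three}, these give
\begin{equation}\label{N2}
N_l(D_l(y)-D_l(x))\le CK2^{k-l}4^{l-j}.
\end{equation}
Since $J_{k_0}$ is constant,
\[
B:=J_j(y)-J_{k+1}(x)=\sum_{l<j}\big(D_l(y)-D_l(x)\big)-\sum_{l=j}^kD_l(x).
\]
Summing \eqref{N1} and \eqref{N2}, we obtain $N_j(B)\le CK2^{k-j}$. By
(P2)--(P4),
\[
|(g_{k+1}(x)-g_j(y))\xi|_j\le C\eta\sum_{l=j}^k1.01^{l-j}\|\xi\|_l\le CK2^{k-j}.
\]
Finally, the definition \eqref{L} gives the identity
\[
T_{j,i}w-\lambda\xi=g_j(y)^{-1}\Big(B^Tw+(1+\lambda)\big(g_{k+1}(x)-g_j(y)\big)\xi\Big)
+J_j(y)^{-1}B\xi .
\]
Therefore $Z\le CK=C\Lambda\eta t+C\Lambda\eta^2Z$. The last term can be
absorbed, since $\Lambda\eta^2$ is small.
\end{proof}

\begin{prop}\label{max}
If $C_0$ is large, then for $x\in\Omega_{k+1}$,
\[
|P_{k+1}(x)|\le\max\Big\{\frac\epsilon2,\ |P_k(x)|+C\Lambda\sigma_k(x)^2\Big\}.
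\]
Consequently \eqref{ind} holds for all $k$.
\end{prop}

\begin{proof}
Choose the eigenvalue with $|\lambda|=|P_{k+1}(x)|$, and assume
$|\lambda|\ge\epsilon/2$. Write $q_i=q_k(x_{k,i})$ and
$T_{k,i}w=\lambda\xi+\theta_i$. By Lemma \ref{freeze} and (P2),
$\|\theta_i\|_k\le C\Lambda\eta^2t$. By \eqref{L}, \eqref{D} and \eqref{Lb},
\begin{align*}
\ip w{D_k\xi}&=-\Lambda\sum_i\phi_{k,i}\,q_i(\lambda\xi+\theta_i,\xi)
-\Lambda\sum_iD\phi_{k,i}(\xi)\,q_i(\lambda\xi+\theta_i,\,b(x)-c_{k,i})\\
&=-\Lambda\lambda\bar s^2+O\big(\Lambda|\lambda|s\sigma+\Lambda^2\eta^2t^2\big).
\end{align*}
Here $\bar s^2=\sum_i\phi_{k,i}\,q_i(\xi)$, and $\bar s^2\ge cs^2$ by (P4). We
also have $|D_k\xi|\le C\Lambda\eta t$, and $|\xi|_k^2=1+O(s^2)$ by (P3). Now
$J_k\xi=w-D_k\xi$, $|w|^2=1+\lambda$ and $\Lambda\eta\le1$. Hence
\[
|J_k\xi|^2-(1+\lambda)|\xi|_k^2
=2\Lambda\lambda\bar s^2+O\big(s^2+\sigma^2+\Lambda|\lambda|s\sigma\big).
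\]
Multiply by the sign of $\lambda$. The right side is then at least
\[
(c\Lambda|\lambda|-C)s^2-C\Lambda\sigma^2 .
\]
Since $\Lambda|\lambda|\ge C_0/2$, we can fix $C_0$ so that the coefficient of
$s^2$ is nonnegative. So the Rayleigh quotient of $P_k(x)$ at $\xi$ has modulus
at least $|\lambda|-C\Lambda\sigma^2$. This proves the inequality.

The domains $\Omega_j$ decrease, so we can iterate at the fixed point $x$. By
(P6), $|P_{k+1}(x)|\le\epsilon/2+C\Lambda\eta^2\le\epsilon$, which closes the
induction.
\end{proof}

\section{Bi-Lipschitz structure of limit spaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_l=\Phi_{l+1}-\Phi_l$. By \eqref{step} and \eqref{Lb},
$|F_l|\le C\Lambda\eta^2r_l$. Hence $\Phi_k$ converges on $B_{r_{k_0}}(p)$ to a
map $\Phi$ with $|\Phi-\Phi_k|\le C\Lambda\eta^2r_k$.

Let $x\ne y$ lie in this ball, and choose $k\ge k_0$ with
$r_k/2<d:=d(x,y)\le2r_k$. For $l<k$, on $B_{5r_l}(x)$ the map $F_l$ is a smooth
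function of $b$ whose second derivative has $g_l(x)$-norm at most
$C\Lambda\eta^2/r_l$. By (P1),
\[
|F_l(y)-F_l(x)-D_l(x)(b(y)-b(x))|\le C\Lambda\eta^2d^2/r_l .
\]
Summing over $l<k$, we get
\[
|\Phi(y)-\Phi(x)-J_k(x)(b(y)-b(x))|\le C\Lambda\eta^2d .
\]
By \eqref{ind} and (P1), $|J_k(x)(b(y)-b(x))|=(1+O(\epsilon))d$. So $\Phi$ is
$(1+C\epsilon)$-bi-Lipschitz. Renaming $\epsilon$ and undoing the initial
rescaling proves the theorem.
\end{proof}

By invariance of domain, $\Phi$ is an open embedding. In particular the image
of a ball $B_r(x)$ in its domain contains $B_{r/(1+\epsilon)}(\Phi(x))$.

It remains to glue these charts. For this we use a classical smoothing
argument (compare [Sh], [TV]). From now on $\Psi$ denotes quantities which tend
to zero with an auxiliary parameter $\epsilon'$, for fixed $n$.

\begin{lem}\label{moll}
Let $O$ be a Riemannian $n$-manifold, possibly incomplete, and let $F:O\to\R^n$
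be locally $(1+\epsilon')$-bi-Lipschitz. Let $\varsigma\ge0$ be a
$\frac1{10}$-Lipschitz function, smooth where it is positive. Suppose that,
whenever $\varsigma(x)>0$, normal coordinates exist on $B_{10\varsigma(x)}(x)$,
and the metric in them is $\epsilon'$-close to the Euclidean one in the
scale-invariant $C^3$ sense. With a fixed radial mollifier $\chi$ supported in
the unit ball, put
\[
F^\varsigma(x)=\int_{T_xO}F\big(\exp_x(\varsigma(x)y)\big)\chi(y)\,dy .
\]
Then $|F^\varsigma-F|\le\Psi\varsigma$. The map $F^\varsigma$ is smooth on
$\{\varsigma>0\}$, is $(1+\Psi)$-bi-Lipschitz on each $B_{\varsigma(x)}(x)$, and
is locally $(1+\Psi)$-bi-Lipschitz on $O$.
\end{lem}

\begin{proof}
Let $\varsigma(x)>0$. By John's theorem [J], in normal coordinates on
$B_{5\varsigma(x)}(x)$ we have $F=A+R$, where $A$ is a rigid motion and
$|R|\le\Psi\varsigma(x)$. In the flat case $A^\varsigma=A$, because $\chi$ is
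radial. In general $A^\varsigma$ is $\Psi$-close to $A$ in the scale-invariant
$C^1$ sense on $B_{\varsigma(x)}(x)$. Differentiating the kernel gives
$|dR^\varsigma|\le\Psi$ there. This proves all assertions but the last. For
nearby points with $d(x,y)\ge\max\{\varsigma(x),\varsigma(y)\}$, the bound
$|F^\varsigma-F|\le\Psi\varsigma$ gives the remaining estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $x$ be a regular point. By volume convergence ([C1], [CC], [WZ1]), for small
$r$ and large $i$, Theorem \ref{main} applies to the rescaled balls $B_r(x_i)$,
where $x_i\to x$. After translation, the charts subconverge to a
$(1+\epsilon')$-bi-Lipschitz map, whose image contains a ball about the image
of $x$. So $x$ has a neighborhood which is $(1+\epsilon')$-bi-Lipschitz to an
open subset of $\R^n$. Let $U$ be the union of these neighborhoods. Its
complement lies in the singular set, which has dimension at most $n-2$ ([CC],
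[WZ1]).

Since $U$ has covering dimension $n$, we can write $U=U_0\cup\dots\cup U_n$,
where each $U_j$ is a disjoint union of chart domains. Suppose that
$Y=U_0\cup\dots\cup U_{j-1}$ has a smooth atlas of $(1+\Psi)$-bi-Lipschitz
charts. Patching their flat metrics by a partition of unity gives a smooth
metric $\hat g$ on $Y$ which is locally $(1+\Psi)$-equivalent to $d$.

Let $\Phi:W\to\R^n$ be one of the charts of $U_j$, and let $O=W\cap Y$. Choose a
function $\varsigma$ on $W$ which is $\frac1{20}$-Lipschitz for $d$, smooth and
positive on $O$, and zero elsewhere. Take it so small that Lemma \ref{moll}
applies on $(O,\hat g)$, and that the two distances are $(1+\Psi)$-equivalent on
the balls $B_{10\varsigma(x)}(x)\subset O$. Extend $\Phi^\varsigma$ by $\Phi$ on
$W\setminus O$. The result is $(1+\Psi)$-bi-Lipschitz on $W$. Indeed, the lemma
handles pairs with $d(x,y)\le\frac12\max\{\varsigma(x),\varsigma(y)\}$, and the
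bound $|\Phi^\varsigma-\Phi|\le\Psi\varsigma$ handles all other pairs. On $O$ the
new chart is smooth with invertible differential, so it is compatible with the
atlas of $Y$. After $n+1$ steps we have a smooth atlas and a metric $\hat g$ on
all of $U$. Finally, choose $\epsilon'$ so that $\Psi\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $\iota:M\to N$ be a Gromov-Hausdorff approximation. Fix $r$ small, depending
on $N$ and $\epsilon'$. Call a map from an open subset of $M$ to $N$ \emph{good}
if it is locally $(1+\Psi)$-bi-Lipschitz and $\Psi r$-close to $\iota$. If $M$ is
close enough to $N$, then volume convergence [C1] and Theorem \ref{main} give
charts on all balls $B_{20r}(z)\subset M$. Composing with a rigid motion and
with the exponential map of $N$ at $\iota(z)$, we get good embeddings
$\Phi_z:B_{20r}(z)\to N$.

Split a maximal $r$-separated subset of $M$ into $m=m(n)$ classes, each of
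which is $50r$-separated. Let $Z_j$ be the union of the first $j$ classes, and
let $t_j=(3-j/m)r$. We construct good maps $F_j$ on the neighborhoods
$B_{t_j}(Z_j)$ by induction. For $j=1$ we use the maps $\Phi_z$.

Given $F_j$ and a point $z$ of class $j+1$, consider $T=F_j\circ\Phi_z^{-1}$ in
normal coordinates at $\iota(z)$. It is locally $(1+\Psi)$-bi-Lipschitz and
$\Psi r$-close to the identity. It is defined on the $cr$-neighborhood of
\[
K=\Phi_z\big(B_{t_{j+1}}(Z_j)\cap B_{5r}(z)\big),\qquad c=\frac1{2m}.
\]
Apply Lemma \ref{moll} with $\varsigma=0$ on $K$, and with $\varsigma=cr/100$
where $cr/4\le d(\cdot,K)\le cr/2$. In the latter region $T^\varsigma$ is
$\Psi$-close to the identity in the scale-invariant $C^1$ sense, so we can
interpolate between the two maps there. We obtain a locally
$(1+\Psi)$-bi-Lipschitz map $T'$ of $\R^n$ which equals $T$ on $K$ and is
$\Psi r$-close to the identity. Define $F_{j+1}=F_j$ on $B_{t_{j+1}}(Z_j)$, and
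$F_{j+1}=T'\circ\Phi_z$ on each $B_{t_{j+1}}(z)$. These definitions agree on
overlaps, and $F_{j+1}$ is good.

The map $F_m:M\to N$ is a local homeomorphism of closed manifolds, hence a
covering. Two points of one fiber are at distance at most $\Psi r$. A shortest
geodesic between them maps to a short loop in $N$, which is contractible, so
the two points coincide. Thus $F_m$ is a homeomorphism. Since both spaces are
length spaces, it is globally $(1+\Psi)$-bi-Lipschitz. For the last assertion
of the theorem, almost maximal volume implies that $M$ is Gromov-Hausdorff
close to $S^n$ by [C2].
\end{proof}

\end{document}
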